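\documentclass{amsart}
\usepackage{amssymb}
\title[A $t$-motivic fundamental group and its associator]{A $t$-motivic fundamental group for $\FF_q[t]$, its associator and multizeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\GG}{{\mathbb{G}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\DD}{{\mathcal{D}}}
\newcommand{\LL}{{\mathcal{L}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cZ}{{\mathcal{Z}}}
\newcommand{\mm}{{\mathfrak{m}}}
\newcommand{\pp}{\tilde{\pi}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}

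\newtheorem{Theorem}{Theorem}

\begin{document}

\begin{abstract}
We construct a $t$-motivic fundamental group of the punctured projective
line, as called for by Anderson and Thakur, and an analog of the Drinfeld
associator satisfying integral shuffle relations. When at least four
$\FF_q$-rational points are removed, we prove that the coefficients of the
associator generate the algebra of multizeta values for $\FF_q[t]$, up to
$p$-power roots. In the same case we prove that the outer Galois action on the
$v$-adic fundamental group cuts out the maximal pro-$p$ extension of the
$v$-th cyclotomic function field that is unramified outside $v$ and split at
infinity.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Much of the theory of Euler's multizeta values is organized by one object, the
unipotent fundamental group of $\PP^1-\{0,1,\infty\}$. It is a group in the
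category of mixed Tate motives \cite{DG}, its periods are recorded by the
Drinfeld associator \cite{Dr}, and it generates all mixed Tate motives over
$\ZZ$ \cite{Br}. Its pro-$p$ version carries an outer Galois action. Anderson
and Ihara \cite{AI} asked whether this action cuts out the whole maximal
pro-$p$ extension of $\QQ(\mu_p)$ unramified outside $p$. For odd regular $p$
it does, by \cite{Sh} and \cite{Br}.

For $\FF_q[t]$, Anderson and Thakur \cite{AT09} attached a mixed Carlitz-Tate
$t$-motive to each multizeta value by writing down a matrix. Their stated main
purpose was to give clues toward a $t$-motivic fundamental group, which they
called $t$-$\pi_1$, from which these motives should descend, and toward an
associator. The values themselves are by now well understood. They span an
algebra \cite{T10} which is graded \cite{Ch}, has a known basis
\cite{ND, CCM, IKLNP}, is polynomial \cite{La}, and carries a coaction
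\cite{Mi, Ts}. Green and Pellarin \cite{GP} have proposed analogs of the
integral shuffle relations for $q^n$-th powers. But as far as we know, neither
the group nor the associator has been found. Two obstacles are pointed out in
\cite{AT09}: the integral shuffle relations fail as they stand, and wild
ramification makes the \'etale fundamental group of an affine curve far too
large.

Both obstacles are removed by prescribing the local monodromy. Classically,
inertia at a puncture acts through the Kummer theory of $\GG_m$. We ask that it
act through the Kummer theory of the Carlitz module. The results are as
follows.
(i) A factorization problem whose only input is the Carlitz logarithm defines
associators. They are group-like, so their coefficients satisfy integral
shuffle relations, in a divided power form (Section 1).
(ii) The associators give the periods of a pro-unipotent groupoid in mixed
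Carlitz-Tate $t$-motives, which we take as $t$-$\pi_1$ (Theorem 1).
(iii) If there are at least four punctures, the coefficients of the
associators and the multizeta values generate the same algebra up to $p$-power
roots. Moreover all the motives of \cite{AT09} descend from $t$-$\pi_1$ after a
Frobenius pull-back (Theorem 2).
(iv) The $v$-adic realization of $t$-$\pi_1$ contains, as a Zariski dense
subgroup, a natural pro-$p$ quotient of the \'etale fundamental group of the
punctured line. With at least four punctures, the analog of the
Anderson-Ihara question for this quotient has an affirmative answer for every
prime $v$ (Theorem 3).

The punctures are $\FF_q$-rational, so the statements needing four of them
apply when $q\geq 3$. They cover $\PP^1-\PP^1(\FF_q)$, which is a natural
counterpart of $\PP^1-\{0,1,\infty\}$: the largest number of pairwise disjoint
sections of $\PP^1$ is three over $\ZZ$ and $q+1$ over $\FF_q[t]$. We do not
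know whether three punctures suffice. We use the word associator for the
generating series of periods of a path torsor, and we claim no pentagon or
hexagon equation.

Several ingredients have precedents. Oi and Ueno \cite{OU} related the
classical associator to a Riemann-Hilbert problem. The free product structure
of pro-$p$ fundamental groups goes back to Harbater \cite{Ha} and Katz and
Gabber \cite{Ka}, and fundamental groups with prescribed wild ramification are
studied in \cite{KP}. The role of the number four in \ref{sub:four} is modeled
on the linear independence of noncrossing partition tensors in characteristic
zero \cite{Ba}, and our argument there is in the spirit of results on sums of
idempotents \cite{PT}. The description of Artin-Schreier towers by nested sums
in \ref{sss:tower} is close to one in \cite{AB}.

\section{The associator}

\subsection{Notation}
We keep the conventions of \cite{AT09}.
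$$\begin{array}{rcl}
q&=&\mbox{a power of the prime $p$}\\
A,\ K,\ K_\infty&=&\FF_q[t],\ \FF_q(t),\ \FF_q((1/t))\\
\tilde K_\infty,\ \OO_\infty&=&\FF_q((1/\tilde t)),\ \FF_q[[1/\tilde t]],
 \mbox{ where }\tilde t^{\,q-1}=-t\\
\Kb&=&\mbox{algebraic closure of $K$ in an algebraic closure of $\tilde K_\infty$}\\
D_n,\ \ell_n&=&\prod_{i=0}^{n-1}(t^{q^n}-t^{q^i}),\ \prod_{i=1}^n(t-t^{q^i})\\
S_d(s)&=&\mbox{sum of $a^{-s}$ over the monic $a\in A$ of degree $d$}\\
\zeta(s_1,\dots,s_r)&=&\sum_{d_1>\dots>d_r\geq0}S_{d_1}(s_1)\cdots S_{d_r}(s_r),
 \mbox{ of weight }\sum s_i\\
C&=&\mbox{the Carlitz module, }C_t(z)=tz+z^q\\
\Omega(T)&=&\tilde t^{-q}\prod_{i\geq1}(1-T/t^{q^i})\\
\pp&=&1/\Omega(t)
\end{array}$$
The twist $f^{(n)}$ of a series in $T$ is obtained by raising its coefficients
to the power $q^n$. We put $1/\ell_d=0$ for $d<0$. Then
\begin{equation}\label{eq:Omega}
\Omega^{(-1)}=(T-t)\Omega,\qquad \Omega^{(d)}(t)=1/(\pp\ell_d)\quad(d\in\ZZ).
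\end{equation}

\subsection{The punctured line}
Fix a subset $B\subset\PP^1(\FF_q)$ and a point $o\in B$. Let $X=\PP^1-B$,
with coordinate $z$. For $c\in B$ put
$$f_c=1/(c-z)\quad(c\neq\infty),\qquad f_\infty=z,\qquad \varpi_c=1/f_c .$$
The local parameter $\varpi_c$ serves as a tangential base point. Put
$\br{z,z'}=z-z'$ and $\br{\infty,z}=-\br{z,\infty}=1$, and define
$$\gamma(c_0,\dots,c_{r+1})=
\frac{\br{c_0,c_{r+1}}}{\br{c_0,c_1}\br{c_1,c_2}\cdots\br{c_r,c_{r+1}}}.$$
We have
\begin{equation}\label{eq:cross}
\gamma(z',c,z)=f_c(z)-f_c(z').
\end{equation}

\subsection{A free product of additive groups}
Let $\DD$ be the $\FF_p$-algebra generated by symbols $e_c^{[n]}$
($c\in B$, $n\geq1$) of weight $n$, subject only to
$$x_c(\lambda)x_c(\mu)=x_c(\lambda+\mu),\qquad\mbox{where }\
x_c(\lambda)=1+\sum_{n\geq1}\lambda^ne_c^{[n]}.$$
It is a free product of divided power algebras. It has a basis of {\em words}
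$e_{c_1}^{[n_1]}\cdots e_{c_r}^{[n_r]}$ with $c_i\neq c_{i+1}$. For a
commutative $\FF_p$-algebra $R$, let $\DD_R$ be the ring of infinite
$R$-linear combinations of words. We write $Y[w]$ for the coefficient of the
word $w$ in $Y$.

Give $\DD$ the coproduct $\Delta$ for which the $x_c(\lambda)$ are group-like,
and let $\Pi(R)$ be the group of group-like elements of $\DD_R$. Then $\Pi$ is
a pro-unipotent group scheme, the free product of copies of $\GG_a$ indexed by
$B$. Its coordinate ring is the graded dual of $\DD$.

\subsection{A factorization problem}

\subsubsection{}
For an $\FF_q$-algebra $R$, let $R\{y\}$ be the ring of arbitrary formal sums
of monomials in variables $y_0,y_1,\dots$ with coefficients in $R$. Twisting
acts on it by $y_d^{(1)}=y_{d+1}$ and by the $q$-th power map on $R$. It fixes
words. Put
$$\LL(f)=\sum_{d\geq0}y_df^{q^d},\qquad\mbox{so that }\ \LL(f)=y_0f+\LL(f)^{(1)}.$$
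For $y_d=1/\ell_d$ this is the Carlitz logarithm.

\subsubsection{}\label{sss:RH}
We look for $G\in\DD_{\FF_q[X]\{y\}}$, equal to $1$ in weight zero, such that
for every $c\in B$ the series
\begin{equation}\label{eq:RH}
G_c:=G\cdot x_c(\LL(f_c))^{-1}
\end{equation}
is regular at $c$, that is, has coefficients in $\FF_q[[\varpi_c]]\{y\}$.

Suppose that $G$ is known in weights less than $n$. Then \eqref{eq:RH}
prescribes the polar parts of $G$ in weight $n$, monomial by monomial, and
partial fractions provide a solution. If $G'$ is another solution, then
$G'G^{-1}$ is regular on all of $\PP^1$, hence independent of $z$. So $G$
exists and is unique up to a constant left factor. The same reasoning applies
in any connected graded algebra, to any local factors equal to $1$ in weight
zero.

Let $h_c$ be the value of $G_c$ at $c$, and normalize $G$ by $h_o=1$. Then the
coefficients of weight $n$ are homogeneous of degree $n$ in the $y_d$. The
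series $\Delta G$ and $G\otimes G$ solve the same normalized problem in
$\DD\otimes\DD$, so $G$, $G_c$ and $h_c$ are group-like. Setting $y_0=0$ turns
$\LL(f_c)$ into its twist, so uniqueness also gives
\begin{equation}\label{eq:shift}
h_c(0,y_0,y_1,\dots)=h_c(y_0,y_1,\dots).
\end{equation}

\subsection{Associators and the integral shuffle}

\subsubsection{}
For $a,b\in B$ put $Z_{ab}=h_a^{-1}h_b$. This does not depend on the
normalization of $G$. We define the {\em associator} from $a$ to $b$ by
$$\Phi_{ab}=Z_{ab}|_{y_d=1/\ell_d}\in\Pi(K_\infty).$$
The substitution converges, because each coefficient is a homogeneous series
over $\FF_q$ and $1/\ell_d\to0$. We have
$$\Phi_{ab}\Phi_{bc}=\Phi_{ac},\qquad \Delta\Phi_{ab}=\Phi_{ab}\otimes\Phi_{ab}.$$

\subsubsection{}
The coefficients of $G$ are made by repeatedly multiplying by logarithms and
taking polar parts, so they are iterated Cauchy integrals. The second equation
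above is their shuffle relation. Over $\QQ$ we would have $e^{[n]}=e^n/n!$, so
its structure constants are those of the classical shuffle product in a
rescaled basis, reduced modulo $p$.

\subsubsection{Example}
Let $0,\infty\in B$ and $o=0$, and write $e_c=e_c^{[1]}$ and
$\Phi=\Phi_{0\infty}$. Then $G[e_\infty]=\LL(z)$, and $G[e_\infty e_0]$ is the
part of $\LL(z)\LL(-1/z)$ of degree at most $0$ in $z$. Hence
$$\Phi[e_\infty e_0]=-\sum_d\ell_d^{-2}=-\zeta(2),$$
and the shuffle relation gives
$$\zeta(2)^2=2\Phi[e_\infty e_0e_\infty e_0]+\Phi[e_\infty^{[2]}e_0^{[2]}].$$
This replaces the classical identity $\zeta(2)^2=2\zeta(2,2)+4\zeta(3,1)$,
whose failure is noted in \cite[3.5]{AT09}. The factor $4=2!\,2!$ has been
absorbed into the divided powers.

\section{Motivic interpretation}

\subsection{The Frobenius structure}

\subsubsection{}
Let $J$ be the continuous $\FF_q\{y\}$-algebra automorphism of
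$\DD_{\FF_q\{y\}}$ given by
$$J(x_c(\lambda))=h_cx_c(\lambda)h_c^{-1}\qquad(c\in B),$$
and put $J_{ab}(w)=h_a^{-1}J(w)h_b$. Thus $J_{oo}=J$ and $J_{ab}(1)=Z_{ab}$.
Since the $h_c$ are group-like,
\begin{equation}\label{eq:structure}
\begin{gathered}
J_{ab}(w)J_{bc}(w')=J_{ac}(ww'),\qquad
\Delta J_{ab}=(J_{ab}\otimes J_{ab})\Delta,\\
J_{cc}(x_c(\lambda))=x_c(\lambda),
\end{gathered}
\end{equation}
and the antipode intertwines $J_{ab}$ with $J_{ba}$. With the words ordered by
weight, $J_{ab}$ is a unipotent lower triangular matrix. Its $(w,w')$ entry is
homogeneous of degree $\wt w-\wt w'$.

\subsubsection{}
Put
\begin{gather*}
F=(J^{(1)})^{-1}J,\qquad
\theta_c=(J^{(1)})^{-1}\big(h_c(h_c^{(1)})^{-1}\big),\qquad
U_c=J^{-1}(G_ch_c^{-1}),\\
g=G\,(G^{(1)})^{-1},\qquad \tilde g=(J^{(1)})^{-1}(g).
\end{gather*}
Directly from the definitions,
$F(x_c(\lambda))=\theta_cx_c(\lambda)\theta_c^{-1}$ and
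\begin{equation}\label{eq:JF}
J_{ab}=J_{ab}^{(1)}F_{ab},\qquad\mbox{where }\ F_{ab}(w)=\theta_a^{-1}F(w)\theta_b.
\end{equation}
Comparing \eqref{eq:RH} with its twist gives
\begin{equation}\label{eq:local}
G_c=g\,G_c^{(1)}\,x_c(-y_0f_c).
\end{equation}
Substitute $G_c=J(U_c)h_c$, multiply on the right by $(h_c^{(1)})^{-1}$ and
apply $(J^{(1)})^{-1}$. The result is
\begin{equation}\label{eq:gauge}
F(U_c)\,\theta_c=\tilde g\,U_c^{(1)}\,x_c(-y_0f_c).
\end{equation}

\subsubsection{Finiteness}\label{sss:finite}
We claim that {\em $\theta_c$ has coefficients in the polynomial ring
$\FF_q[y]$, that $\tilde g$ has coefficients in $\FF_q[X][y]$, and that $U_c$
has coefficients in $\FF_q[y][[\varpi_c]]$}.

Assume this in weights less than $n$, where $n\geq 1$. Writing a subscript $n$
for the part of weight $n$, we get from \eqref{eq:gauge} that
$$r_c:=\tilde g_n-\theta_{c,n}-(U_{c,n}-U_{c,n}^{(1)})$$
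has coefficients in $\FF_q[y]((\varpi_c))$. Now $U_{c,n}$ vanishes at $c$, and
$\theta_{o,n}=0$. So $\tilde g_n$ has the same polar part at $c$ as $r_c$, and
the same constant term at $o$ as $r_o$. This proves the claim for
$\tilde g_n$, and taking constant terms at $c$ proves it for $\theta_{c,n}$.
It follows that $V=U_{c,n}-U_{c,n}^{(1)}$ has coefficients in
$\varpi_c\FF_q[y][[\varpi_c]]$. Finally $U_{c,n}=\sum_{j\geq0}V^{(j)}$, and
$V^{(j)}$ is divisible by $\varpi_c^{q^j}$. This completes the induction.

In particular, each entry of $F_{ab}$ is a polynomial in the $y_d$.

\subsection{The $t$-motives and their periods}

\subsubsection{}
We recall the shape of the mixed Carlitz-Tate (dual) $t$-motives in
\cite[2.5]{AT09}. Such a motive is given by a diagonal matrix $\Lambda$ of
powers of $\Omega$ and a unipotent lower triangular matrix $Q$ of polynomials
in $T$. It is uniformized by an entire unipotent matrix $L$ with
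\begin{equation}\label{eq:unif}
(\Lambda^{-1}Q\Lambda)L^{(1)}=L .
\end{equation}
Its rigid analytic trivialization is $\Lambda L$, and its period matrix is
$(\Lambda L)^{-1}|_{T=t}$. We allow negative powers in $\Lambda$; they
disappear after tensoring with a power of the Carlitz motive.

\subsubsection{}\label{sss:motive}
Restrict $J_{ab}$ and $F_{ab}$ to words of weight at most $n$. By
\ref{sss:finite} we can choose $N$ such that $F_{ab}$ involves only
$y_0,\dots,y_N$. Substitute $y_d=\Omega^{(d-N)}$ and put
$$\Lambda=\mathrm{diag}(\Omega^{-\wt w}),\qquad L=J_{ab}^{-1},\qquad
Q=\Lambda F_{ab}^{-1}\Lambda^{-1}.$$
The shift by $N$ is the device of delayed interpolation from
\cite[2.4.4]{AT09}.

The matrix $L$ is entire, because $\Omega^{(d)}\to0$ uniformly on every disc.
Equation \eqref{eq:unif} is the inverse of \eqref{eq:JF}. For $j\geq0$ we have
$$\Omega^{(-j)}=(T-t)(T-t^{1/q})\cdots(T-t^{1/q^{j-1}})\,\Omega,$$
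so by homogeneity the entries of $Q$ lie in $\FF_q[t^{1/q^N}][T]$. For the
same reason, increasing $N$ multiplies $\Lambda L$ on the left by a unipotent
polynomial matrix, and so does not change the motive.

By \eqref{eq:Omega} and \eqref{eq:shift}, the value of $L^{-1}$ at $T=t$ is
$J_{ab}$ at $y_d=1/(\pp\ell_d)$. So the $(w,w')$ entry of the period matrix is
$\pp^{-\wt w}$ times the $(w,w')$ entry of $J_{ab}$ at $y_d=1/\ell_d$.

\subsubsection{}
A weight-preserving $\FF_p$-linear map that intertwines the matrices $J_{ab}$,
or tensor products of them, also intertwines the trivializations $\Lambda L$.
It therefore defines a morphism of motives, in the opposite direction. By
\eqref{eq:structure} this applies to all the structure maps of $\DD$ and to
the inclusions of the divided power subalgebras. We have proved the following.

\begin{Theorem}
For $a,b\in B$, the matrices of \ref{sss:motive} make the coordinate ring of
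$\Pi$ an increasing union of uniformizable mixed Carlitz-Tate $t$-motives over
the perfection of $A$. Let $\Pi_{ab}$ denote $\Pi$ with this structure. The
$\Pi_{ab}$ form a pro-unipotent groupoid in $t$-motives, and
$x_c\colon\GG_a\to\Pi_{cc}$ is a morphism from the vector group of the Carlitz
motive. The first column of the period matrix of $\Pi_{ab}$ consists of the
numbers $\pp^{-\wt w}\Phi_{ab}[w]$.
\end{Theorem}

We call this groupoid $t$-$\pi_1(X)$.

\section{Comparison with multizeta values}

\subsection{From the associator to multizeta values}\label{sub:upper}

\subsubsection{}
Iterating \eqref{eq:JF} gives $J_{ab}=\cdots F_{ab}^{(2)}F_{ab}^{(1)}F_{ab}$.
Take $N$ as in \ref{sss:motive} and substitute $y_d=1/\ell_{d-N}$. By
\eqref{eq:shift}, each coefficient of $\Phi_{ab}$ of weight $n$ is then an
$\FF_q$-linear combination of sums
\begin{equation}\label{eq:shifted}
\sum_{d_1>\dots>d_r\geq0}m_1(d_1)\cdots m_r(d_r).
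\end{equation}
Here the $m_i(d)$ are nonconstant monomials in $1/\ell_d,\dots,1/\ell_{d-N}$,
of total degree $n$.

\subsubsection{}
Let $\zeta_{<d}(s)$ be the part of $\zeta(s)$ with $d_1<d$, and let it be $1$
for the empty tuple. Carlitz's formula (see \cite{T}) reads
$$\frac1{D_d}\prod_{a\in A,\ \deg a<d}(x-a)=\sum_{k\geq0}\frac{x^{q^k}}{D_k\ell_{d-k}^{q^k}} .$$
Taking the logarithmic derivative gives
$$\sum_{k\geq0}\frac{x^{q^k}}{D_k\ell_{d-k}^{q^k}}
=\frac{x}{\ell_d}\Big(1+\sum_{j\geq1}\zeta_{<d}(j(q-1))\,x^{j(q-1)}\Big)^{-1}.$$
As $1/\ell_d=S_d(1)$, it follows that $1/\ell_{d-k}^{q^k}$ is $S_d(1)$ times a
polynomial of weight $q^k-1$ in the $\zeta_{<d}(j)$. The coefficients of this
polynomial are in $K$ and do not depend on $d$.

We now use Thakur's product formula \cite{T10}, in the form given in
\cite[\S2.3]{CCM}. It says that the span of the sequences
$d\mapsto\zeta_{<d}(s)$, and the span of the sequences
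$d\mapsto S_d(s_1)\zeta_{<d}(s_2,\dots,s_r)$, are both closed under
multiplication, with weights adding. So each $m_i^{q^N}$ lies in the second
span. Summing over $d_r,\dots,d_1$ in turn, we find that the $q^N$-th power of
\eqref{eq:shifted} is a $K$-linear combination of multizeta values of weight
$nq^N$.

The converse takes more work. We first compute some of the coefficients
exactly.

\subsection{A closed formula}\label{sub:formula}

\subsubsection{}
Let $d=(d_1,\dots,d_n)$ be a tuple of nonnegative integers, which we call
{\em levels}, and put $d_0=d_{n+1}=-1$. Call a pair $0\leq i<j\leq n+1$
{\em visible} if
$$d_l>\max(d_i,d_j)\quad\mbox{for all $l$ with } i<l<j .$$
The pairs $(i,i+1)$ and $(0,n+1)$ are always visible. A {\em colouring}
$c=(c_0,\dots,c_{n+1})$, with values in any set, is {\em proper} for $d$ if
$c_i\neq c_j$ for every visible pair. Given independent variables $v_k(d)$
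($k,d\geq0$) and a tuple of {\em types} $k=(k_1,\dots,k_n)$, put
$$R(c,k)=\sum_{d:\ c\ \text{proper for}\ d}v_{k_1}(d_1)\cdots v_{k_n}(d_n).$$
This is zero unless $c_0\neq c_{n+1}$ and $c_i\neq c_{i+1}$ for all $i$.

Write $e_{c,k}=e_c^{[q^k]}$. We will show that if these inequalities hold and
all $c_i$ lie in $B$, then
\begin{equation}\label{eq:formula}
Z_{c_0c_{n+1}}[e_{c_1,k_1}\cdots e_{c_n,k_n}]=\gamma(c_0,\dots,c_{n+1})\,R(c,k),
\end{equation}
where $v_k(d)=y_{d-k}^{q^k}$ for $d\geq k$ and $v_k(d)=0$ for $d<k$. Note that
the factor $\gamma$ lies in $\FF_q^\times$.

\subsubsection{}
Sending $e_c^{[n]}$ to zero whenever $n$ is not a power of $q$ maps $\DD$ onto
the algebra with generators $e_{c,k}$ and relations $e_{c,k}e_{c,l}=0$. The
coefficient in \eqref{eq:formula} can be computed in this quotient. There the
local factor $x_c(\LL(f_c))$ becomes
$$1+\sum_{d\geq0}f_c^{q^d}Y_c(d),\qquad Y_c(d)=\sum_kv_k(d)e_{c,k}.$$
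We prove \eqref{eq:formula} for the factorization problem with these local
factors and independent variables $v_k(d)$. A monomial involves only finitely
many levels. So we may assume that $v_k(d)=0$ for $d\geq M$, and use induction
on $M$. The case $M=0$ is trivial.

\subsubsection{One level}
Let $Y_c$ ($c\in B$) be elements with no term of weight zero such that
$Y_c^2=0$. Put
$$\Gamma(z',z)=\sum_{r\geq0}\ \sum_{c_i\neq c_{i+1}}
\gamma(z',c_1,\dots,c_r,z)\,Y_{c_1}\cdots Y_{c_r}.$$
This has at most simple poles in each variable, all in $B$. Fix $z'\notin B$
and $c\in B$. Let $\Gamma^\circ(z)$ be the sum of the terms that do not end in
$Y_c$; it is regular at $c$. By \eqref{eq:cross},
$$\Gamma(z',z)=\Gamma^\circ(z)+(f_c(z)-f_c(z'))\,\Gamma^\circ(c)Y_c .$$
Hence $\Gamma\cdot(1-f_cY_c)=\Gamma-f_c\Gamma^\circ Y_c$ is regular at $c$. So
$\Gamma(z',\cdot)$ solves the factorization problem with local factors
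$1+f_cY_c$. Since $\Gamma(z,z)=1$, uniqueness gives
$$\Gamma(z',z_1)^{-1}\Gamma(z',z_2)=\Gamma(z_1,z_2).$$

\subsubsection{The inductive step}
Use primes for the solution of the problem with $v_k(d+1)$ in place of
$v_k(d)$. Form $\Gamma$ with $Y_c=h_c'Y_c(0)h_c'^{-1}$. We claim that
$$G(z)=\Gamma(z',z)\,G'(z^q)$$
solves the original problem. Indeed
$$G_c=\Gamma(z',z)\,G_c'(z^q)\,(1-f_cY_c(0)),\qquad
G_c'(z^q)=h_c'+O(\varpi_c^q).$$
The term $h_c'$ contributes $\Gamma\cdot(1-f_cY_c)h_c'$, which is regular. The
remainder contributes $O(\varpi_c^{q-2})$.

Let $a\neq b$, and let $\nu=e_{a,k}$ and $\nu'=e_{b,l}$. Since
$\nu Y_a(0)=0=Y_b(0)\nu'$, we have
$$\nu\,G_a(z_1)^{-1}G_b(z_2)\,\nu'
=\nu\,G_a'(z_1^q)^{-1}\,\Gamma(z_1,z_2)\,G_b'(z_2^q)\,\nu' .$$
Take the constant term at $z_1=a$, $z_2=b$. The poles of $\Gamma$ are simple
and $q\geq2$, so we may first replace $G_a'$ and $G_b'$ by $h_a'$ and $h_b'$.
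The terms of $\Gamma$ that begin with $Y_a$ or end with $Y_b$ then drop out,
and we obtain
$$\nu Z_{ab}\nu'=\sum\gamma(a,c_1,\dots,c_r,b)\,
\nu Z'_{ac_1}Y_{c_1}(0)Z'_{c_1c_2}\cdots Y_{c_r}(0)Z'_{c_rb}\nu' .$$
The sum is over sequences $a,c_1,\dots,c_r,b$ with neighbouring terms
distinct. In a factor $Z'_{cc'}$, only the words that neither begin with the
colour $c$ nor end with the colour $c'$ survive.

The right side of \eqref{eq:formula} satisfies the same recursion. The
positions of level $0$ cut $\{0,\dots,n+1\}$ into intervals sharing their
endpoints. Every visible pair other than $(0,n+1)$ lies in one of these
intervals. So $c$ is proper exactly when it is proper on each interval, with
the interior levels lowered by one. The factors $\gamma$ multiply correctly by
telescoping. This proves \eqref{eq:formula}.

\subsection{Four colours suffice}\label{sub:four}
From now until Theorem 2 we assume $|B|\geq4$. We show that {\em for a
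colouring $\kappa$ with values in an arbitrary finite set $I$, the series
$R(\kappa,k)$ is an $\FF_p$-linear combination of series $R(c,k)$ with $c$
taking values in $B$}.

\subsubsection{}
We first construct operators $P_c^i$ ($c\in B$, $i\in I$) on a nonzero
$\FF_p$-vector space such that
\begin{equation}\label{eq:magic}
P_c^iP_c^j=\delta_{ij}P_c^i,\qquad \sum_{c\in B}P_c^i=1 .
\end{equation}
Let $V$ be the unital algebra freely generated by two families
$(\epsilon_i)_{i\in I}$ and $(\epsilon'_i)_{i\in I}$, each consisting of
orthogonal idempotents. It has a basis of products in which the two families
alternate. Let the free algebra on symbols $\xi_i$ act on $V$, with $\xi_i$
acting as left multiplication by $\epsilon_i+\epsilon_i'$.

Modulo shorter products, $\xi_{i_1}\cdots\xi_{i_m}\cdot1$ is the sum of the two
alternating products with subscripts $i_1,\dots,i_m$, while
$\xi_{i_1}\cdots\xi_{i_{m-1}}\cdot\epsilon_{i_m}$ is one of them. So $V$ is a
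free module with basis $\{1\}\cup\{\epsilon_i\}$. The automorphism
$\xi_i\mapsto1-\xi_i$ of the free algebra therefore gives a linear
automorphism $U$ of $V$ with
$$U(\epsilon_i+\epsilon_i')U^{-1}=1-\epsilon_i-\epsilon_i' .$$
For four elements of $B$ we take $P_c^i$ to be $\epsilon_i$, $\epsilon_i'$,
$U\epsilon_iU^{-1}$ and $U\epsilon_i'U^{-1}$. For the others we take zero.

\subsubsection{}
For a partition $\tau$ of $\{0,\dots,n+1\}$, let $\delta_\tau(c)$ be $1$ if
the colouring $c$ is constant on each block, and $0$ otherwise. Call $\tau$
{\em noncrossing} if there are no $i<i'<j<j'$ with $i,j$ in one block and
$i',j'$ in another. For such $\tau$,
\begin{equation}\label{eq:NC}
\sum_{c\in B^{n+2}}\delta_\tau(c)\,P_{c_0}^{\kappa_0}\cdots P_{c_{n+1}}^{\kappa_{n+1}}
=\delta_\tau(\kappa).
\end{equation}
Indeed some block of $\tau$ is an interval. By \eqref{eq:magic}, summing over
its colour gives the scalar $1$ if $\kappa$ is constant on it, and $0$
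otherwise. We remove this block and use induction.

\subsubsection{}
Fix levels $d$. Two visible pairs $(i,j)$ and $(i',j')$ cannot satisfy
$i<i'<j<j'$, for then $d_{i'}>d_j>d_{i'}$. So the connected components of any
set of visible pairs form a noncrossing partition. The indicator function of
proper colourings is $\prod(1-\delta_{c_ic_j})$, taken over the visible pairs.
Expanding the product writes it as an integer combination of the $\delta_\tau$
with $\tau$ noncrossing, independently of the set of colours. Hence
\eqref{eq:NC} holds for this indicator function too. Choose a linear form
$\varepsilon$ on operators with $\varepsilon(1)=1$. Summing over $d$, we get
$$R(\kappa,k)=\sum_{c\in B^{n+2}}
\varepsilon\big(P_{c_0}^{\kappa_0}\cdots P_{c_{n+1}}^{\kappa_{n+1}}\big)R(c,k),$$
as required.

\subsection{From multizeta values to the associator}

\subsubsection{}\label{sss:special}
Let $\cE$ be the ring of entire series in $T$ with coefficients in
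$\OO_\infty$, with the nonzero elements of $\FF_q[T]$ inverted. Put
$\varphi(f)(T)=f(T^q)$. Then $\varphi$ commutes with twisting, and
$\varphi(f)^{(1)}=f^q$. Put
\begin{equation}\label{eq:uk}
u_k=\varphi^k(\Omega)=(\Omega^{(-k)})^{q^k}
=\Omega^{q^k}\prod_{j=1}^k(T^{q^k}-t^{q^j}).
\end{equation}
We give $u_k$ and its twists the weight $q^k$. Formally, we work in $\cE[W]$
with $W\Omega$ in place of $\Omega$, where $W^{(1)}=W$ and $\varphi(W)=W^q$,
and weight means degree in $W$. We suppress $W$ from the notation. The sums
below converge because, on each disc, $u_k^{(d)}\to0$ and the positive twists
of an entire series over $\OO_\infty$ stay bounded.

From now on $R(c,k)$ denotes the element of $\cE$ obtained by putting
$v_k(d)=u_k^{(d)}$. Let $R^0(c,k)$ be the same sum with $u_k^{(d)}$ replaced
by $0$ for $d<k$. By \eqref{eq:formula}, for $c$ with values in $B$, this is
an $\FF_q$-multiple of a coefficient of some $Z_{ab}$ at $y_d=\Omega^{(d)}$.

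The difference between $R$ and $R^0$ is harmless, in two ways. First, they
agree at $T=t$, by \eqref{eq:Omega}. Second, they generate the same algebra
over the ring generated by the $u_k^{(d)}$. To see this, take $M$ larger than
all the types, and sort the terms according to the positions of level less
than $M$. This writes each of $R(c,k)$ and $R^0(c,k)$ as $R(c,k)^{(M)}$ plus a
polynomial in the $u_k^{(d)}$ and in series $R^{(M)}$ of smaller length. Now
use induction on the length.

\subsubsection{Two rings}\label{sss:rings}
Let $\cP$ be the $\FF_q(T)$-algebra generated by the $R(c,k)$ with $c$ taking
values in $B$. Given types $k_1,\dots,k_n$ and a set of disjoint pairs in
$\{0,\dots,n\}$, consider the sum of $\prod u_{k_i}^{(d_i)}$ over all $d$ for
which every one of the pairs is visible. This sum lies in $\cP$. Indeed, give
each pair a colour of its own and every other position a new colour. By
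\ref{sub:four}, the sum over the $d$ for which none of the pairs is visible
lies in $\cP$. Then apply inclusion and exclusion over subsets of the pairs.

Let $\cC\subset\cP$ be the $\FF_q(T)$-span of those sums in which no pair
contains $0$. Concatenation shows that $\cC$ is a ring. Both rings are stable
under $\varphi$, which raises every type by one. For $f\in\cC$ and $k,l\geq0$
we have
\begin{equation}\label{eq:ops}
\sum_{d\geq0}u_k^{(d)}f^{(d+1)}\in\cP,\qquad
\sum_{d,e\geq0}u_k^{(d)}u_l^{(e)}f^{(\max(d,e)+1)}\in\cC .
\end{equation}
For the first, append a position and pair it with $0$. For the second, add a
position at each end and pair these two.

\subsubsection{}
Let $\cC'$ be the ring of all $f$ such that $\varphi^N(f)\in\cC$ for some $N$.
Define $\cP'$ in the same way. Then \eqref{eq:ops} holds for $\cC'$ and
$\cP'$. The gain is that {\em $\cC'$ is stable under twisting}, because
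$$\varphi^{N+1}(f^{(1)})=\varphi^N(f)^q .$$
Since $\sum_du_k^{(d)}\in\cC$, subtracting its twist shows that $u_k\in\cC'$.

Write $u=u_0$ and $\eta=u_1$, so that $\eta^{(1)}=u^q$. From
$u=(T-t^q)u^{(1)}$ and $\eta=(T^q-t^q)\eta^{(1)}$ we get
\begin{equation}\label{eq:caso}
u^{(1)}\eta-u\eta^{(1)}=(T^q-T)\,u^{(1)}u^q .
\end{equation}
In particular $u^{q+1}\in u^{(1)}\cC'$. Applying $\varphi^{k+1}$ gives
$u_{k+1}^{q+1}\in u_k^q\,\cC'$. Two facts about divisibility in $\cC'$ follow.
Some power $\eta^{m_1}$ is divisible by $u^{(1)}u^q$. And every $u_k$ with
$k\geq1$ has a power divisible by $\eta$.

\subsubsection{}
For $s\geq1$ put
$$I_s(f)=\sum_{d\geq0}(u^s)^{(d)}f^{(d+1)} .$$
We claim that
\begin{equation}\label{eq:I1}
I_1(f)\in\cP'\quad\mbox{and}\quad\eta^{m_1}I_1(f)\in\cC'\qquad\mbox{for all }f\in\cC'.
\end{equation}
The first assertion is in \eqref{eq:ops}. For the second, let $\alpha=I_1(f)$
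and $\beta=\sum_d\eta^{(d)}f^{(d+1)}$. Each differs from its twist by an
element of $\cC'$. Take the second sum in \eqref{eq:ops} with $(k,l)=(0,1)$,
and subtract its twist. This shows that
$u\beta^{(1)}+\eta\alpha^{(1)}+u\eta f^{(1)}\in\cC'$. Hence
$$u\beta+\eta\alpha\in\cC',\qquad u^{(1)}\beta+\eta^{(1)}\alpha\in\cC',$$
the second by twisting the first. Eliminating $\beta$ and using
\eqref{eq:caso}, we get $u^{(1)}u^q\alpha\in\cC'$. This proves \eqref{eq:I1}.

\subsubsection{}
Next we show that for each $s$ there is an $m_s$ such that
\begin{equation}\label{eq:Is}
I_s(f)\in\cP'\quad\mbox{and}\quad\eta^{m_s}I_s(f)\in\cC'\qquad
\mbox{for all }f\in\eta^{m_s}\cC'.
\end{equation}
Splitting a double sum according to the order of its two indices gives
$$I_{s+1}(fh)=I_s(f)I_1(h)-I_s(fI_1(h))-I_1(hI_s(f)).$$
Assume \eqref{eq:Is} for $s$, and take $h=\eta^{m_s}$ and
$f\in\eta^{m_s+m_1}\cC'$. Then $fI_1(h)\in\eta^{m_s}\cC'$ and
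$hI_s(f)\in\cC'$. So each term on the right lies in $\cP'$, and lies in $\cC'$
after multiplication by $\eta^{m_s+m_1}$. We may therefore take
$m_{s+1}=2m_s+m_1$.

\subsubsection{Nested sums}\label{sss:nested}
Put $\Sigma(f)=\sum_{d\geq1}f^{(d)}$ and $M=m_q+1$. Since
$\Sigma(\eta f)=I_q(f)$, we have $\Sigma(f)\in\cP'$ and
$\eta^M\Sigma(f)\in\cC'$ for all $f\in\eta^M\cC'$. By induction on $r$, for
$a_1,\dots,a_r\in\eta^{2M}\cC'$ the sum
$$\sum_{d_1>\dots>d_r\geq0}a_1^{(d_1+1)}\cdots a_r^{(d_r+1)}
=\Sigma\big(a_r\,\Sigma(a_{r-1}\cdots\Sigma(a_1)\cdots)\big)$$
lies in $\cP'$, and its product with $\eta^M$ lies in $\cC'$.

Now let $b_1,\dots,b_r\in\FF_q(T)[u_0,u_1,\dots]$ be homogeneous of positive
weight, and put
\begin{equation}\label{eq:nested}
\Xi=\sum_{d_1>\dots>d_r\geq0}b_1^{(d_1)}\cdots b_r^{(d_r)} .
\end{equation}
Each $\varphi(b_i)$ is a polynomial without constant term in the $u_k$ with
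$k\geq1$. So for large $N$ the element $a_i=\varphi(b_i)^{q^{N-1}}$ lies in
$\eta^{2M}\cC'$. Also $a_i^{(1)}=b_i^{q^N}$. Hence $\Xi^{q^N}\in\cP'$.
Enlarging $N$, we conclude that
\begin{equation}\label{eq:key}
\varphi^N(\Xi)^{q^N}\in\cP .
\end{equation}

\subsubsection{}
Let $H_s$ be the Anderson-Thakur polynomials and $\Gamma_s\in A$ the Carlitz
gamma values. Replacing $x$ by $x\Omega$ in the generating series
\cite[2.4.2]{AT09} and using \eqref{eq:uk}, we get
$$\sum_{s\geq0}\frac{H_s\Omega^s}{\Gamma_{s+1}|_{t=T}}\,x^s
=\Big(1-\sum_{k\geq0}\frac{u_k}{D_k|_{t=T}}\,x^{q^k}\Big)^{-1}.$$
So we may take $b_i=H_{s_i-1}\Omega^{s_i}$ in \eqref{eq:nested}. By
\cite[2.5.4, 2.5.6]{AT09}, the resulting sums $\Xi$ are the entries of the
matrices $L$ that uniformize the multizeta motives, and
$$\Xi(t)=\Gamma_{s_1}\cdots\Gamma_{s_r}\,\zeta(s_1,\dots,s_r)/\pp^{s_1+\dots+s_r}.$$
Since $b_i^{(d)}(t)=0$ for $d<0$, we have
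$\varphi^N(\Xi)(t)=\Xi^{(-N)}(t)^{q^N}=\Xi(t)^{q^N}$. Now evaluate
\eqref{eq:key} at $T=t$, and cancel the powers of $\pp$ by homogeneity. We
find that $\zeta(s_1,\dots,s_r)^{q^{2N}}$ is a homogeneous polynomial over $K$
in the coefficients of the $\Phi_{ab}$.

\subsubsection{}
Consider the $\Kb(T)$-algebra generated by $\Omega^{\pm1}$ and the entries of
the trivializations in \ref{sss:motive}. It is stable under twisting in both
directions, and by \ref{sss:special} it contains $\cP$. Since
$\varphi^N(\Xi)^{q^N}=\varphi^{2N}(\Xi)^{(N)}$, it contains
$\varphi^{2N}(\Xi)$. So, for large $N$, it contains all the entries of the
trivialization of a given multizeta motive pulled back by $\varphi^{2N}$.

By Papanikolas \cite[\S4]{P}, the entries and the inverse determinant of a
trivialization generate the coordinate ring of a torsor under the Tannakian
Galois group. Hence adjoining the pulled-back motive to $t$-$\pi_1(X)$ does not
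change the Galois group.

Let $\cZ_n$ be the $K$-span of the multizeta values of weight $n$. Let $\cA_n$
be the $K$-span of the products of coefficients of the $\Phi_{ab}$ of total
weight $n$. We can now state the outcome of this section.

\begin{Theorem}
Let $n\geq0$ and let $N$ be large enough in terms of $n$ and $q$.
\begin{enumerate}
\item[(a)] For any $B$, the $q^N$-th power map sends $\cA_n$ into
$\cZ_{nq^N}$.
\item[(b)] If $|B|\geq4$, the $q^N$-th power map sends $\cZ_n$ into
$\cA_{nq^N}$. Thus the algebra generated by the coefficients of the
associators and the algebra of multizeta values have the same perfection.
\item[(c)] If $|B|\geq4$, each multizeta motive of \cite{AT09} of weight $n$,
pulled back by $T\mapsto T^{q^N}$, lies in the Tannakian category of
pre-$t$-motives generated by $t$-$\pi_1(X)$.
\end{enumerate}
\end{Theorem}

\section{The \'etale fundamental group and its Galois action}

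\subsection{Covers with Carlitz inertia}

\subsubsection{}
Fix a monic prime $v$ of $A$, and regard it also as a polynomial in $T$. For
an $\FF_q$-algebra $R$ put
$$\widehat R=\varprojlim_n\ R\otimes_{\FF_q}\FF_q[T]/v^n,\qquad A_v=\widehat{\FF_q},$$
with twisting acting on $R$. The {\em coordinates} of an element of
$\widehat R$ are its coefficients in $R$ with respect to bases of the
$\FF_q[T]/v^n$. If $R$ is a field, the ring fixed by twisting is $A_v$. Entire
series in $T$ can be reduced modulo $v^n$, since the roots of $v$ have absolute
value at most $1$. Throughout this section we substitute $y_d=\Omega^{(d)}$.

\subsubsection{}
The equation
\begin{equation}\label{eq:Kummer}
\lambda-\lambda^{(1)}=\Omega f
\end{equation}
expresses the Kummer theory of the Carlitz module. Indeed
$m=-\lambda/\Omega^{(-1)}$ satisfies $m^{(1)}+tm-Tm=f$. The solutions of this
equation modulo $v^n$ correspond, through the coefficient of the highest power
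of $T$, to the solutions of $C_{v^n}(x)=f$. The case $f=0$ shows that the
coordinates of $\Omega$ generate $K(C[v^\infty])$. It also shows that
$$\sigma\Omega=\chi(\sigma)^{-1}\Omega\qquad\mbox{for }\sigma\in G_K=\Aut(\Kb/K),$$
where $\chi\colon G_K\to A_v^\times$ is the Carlitz character; see
\cite{AT90}.

\subsubsection{}
For $c\in B$ let $I_c$ be the absolute Galois group of $\Kb((\varpi_c))$, and
let $\lambda_c$ solve \eqref{eq:Kummer} for $f=f_c$. Then
$\tau\mapsto\tau\lambda_c-\lambda_c$ is a homomorphism $I_c\to A_v$. It is
surjective, because $f_c$ has a simple pole. We define $\pi_v(X)$ to be the
largest pro-$p$ quotient of $\pi_1(X_{\Kb})$ in which each $I_c$ acts through
this homomorphism. The Kummer towers are defined over $K$, so there is an outer
action
$$G_K\to\Out(\pi_v(X)).$$

The maximal pro-$p$ quotients of $\pi_1(X_{\Kb})$ and of the $I_c$ are free.
By Artin-Schreier theory and partial fractions, the restriction map
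$H^1(X_{\Kb},\FF_p)\to\bigoplus_cH^1(I_c,\FF_p)$ is bijective. So the first of
these quotients is the free pro-$p$ product of the others; compare
\cite{Ha, Ka}. Hence $\pi_v(X)$ is the free pro-$p$ product of $|B|$ copies of
$A_v$.

\subsubsection{}\label{sss:inj}
The $x_c$ define a homomorphism $\iota$ from this free pro-$p$ product to
$\Pi(A_v)$. Let $K_v$ be the fraction field of $A_v$. The image of $\iota$
spans $\DD\otimes K_v$ in bounded weight, so it is Zariski dense. We check that
$\iota$ is injective.

The group algebra over $K_v$ of the abstract free product is the direct sum,
over sequences $c_1,\dots,c_r$ with $c_i\neq c_{i+1}$, of the tensor products
of the corresponding augmentation ideals. Functions
$\psi_1,\dots,\psi_r\colon A_v\to K_v$ vanishing at $0$ define a linear form on
one summand, and so a function $[\psi_1|\cdots|\psi_r]$ on the abstract group.
Its values are integer combinations of products of values of the $\psi_i$. So
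it depends continuously on the $\psi_i$ in the supremum norm.

For $\psi_i(\lambda)=\lambda^{n_i}$, this function is a coefficient of
$\iota$. Polynomials are dense in the continuous functions $A_v\to K_v$. So for
all continuous $\psi_i$, the function extends continuously to the pro-$p$
product and factors through $\iota$. On the other hand, the augmentation ideal
of a finite $p$-group is nilpotent. So every $\FF_p$-valued function on a
finite quotient is a finite sum of such functions, with locally constant
$\psi_i$. This proves injectivity.

\subsection{Comparison with $t$-$\pi_1$}

\subsubsection{}\label{sss:E}
Let $E$ be the field generated over $K$ by the coordinates of $\Omega$ and of
the coefficients of the $h_c$. Let $E_v$ be the maximal pro-$p$ extension of
$E_0=K(C[v])$ that is unramified outside $v$ and in which all infinite places
split completely. We show that $E\subset E_v$.

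The field $E$ is generated by the coordinates of the matrices
$\Lambda J_{ab}^{-1}$. By \eqref{eq:JF} these are fundamental matrices of
Frobenius equations over $\widehat K$, so $E/K$ is Galois. From
$h_c=J^{(1)}(\theta_c)h_c^{(1)}$ and \ref{sss:finite}, each difference
$h_c[w]-h_c[w]^{(1)}$ is a polynomial in the $\Omega^{(d)}$ and in twists of
coefficients of smaller weight. So $E$ is obtained from $K(C[v^\infty])$ by
successively solving equations $x-x^q=b$ with $b$ integral over $A[1/v]$. Thus
$E/E_0$ is pro-$p$ and unramified outside $v$ and $\infty$. Finally
$E\subset\tilde K_\infty$, which is the completion of $E_0$ at an infinite
place. Since $E/K$ is Galois, all infinite places of $E_0$ split completely in
$E$.

\subsubsection{}
By \ref{sss:finite}, the series $g=J^{(1)}(\tilde g)$ has coordinates in
$E[X]$, and $G_c=J(U_c)h_c$ has coordinates in $E[[\varpi_c]]$. The equation
\begin{equation}\label{eq:KZ}
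Y=g\,Y^{(1)}
\end{equation}
is our analog of the Knizhnik-Zamolodchikov equation. It is a triangular system
of Artin-Schreier equations with coefficients regular on $X$, so it defines a
pro-$p$ \'etale cover of $X_{\Kb}$. By \eqref{eq:local} and \eqref{eq:Kummer},
it has the group-like solution
$$Y_c=G_c\,x_c(\lambda_c)$$
over the algebraic closure of $\Kb((\varpi_c))$.

Put $Y=Y_o$, and define $\rho\colon\pi_1(X_{\Kb})\to\Pi(A_v)$ by
$\tau Y=Y\rho(\tau)$. After choosing a place above $c$, we have $Y=Y_cn_c$ for
some $n_c\in\Pi(A_v)$. Hence
$$\rho(\tau)=n_c^{-1}\,x_c(\tau\lambda_c-\lambda_c)\,n_c\qquad(\tau\in I_c).$$
So $\rho$ factors through $\pi_v(X)$. There it equals $\iota$ followed by the
automorphism $x_c\mapsto n_c^{-1}x_cn_c$ of $\Pi$. By \ref{sss:inj} it is
injective, with Zariski dense image.

\subsubsection{}
For $\sigma\in G_K$ let $\delta_\sigma$ be multiplication by
$\chi(\sigma)^{-n}$ in weight $n$. By \ref{sss:finite} and homogeneity,
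$\sigma(F)=\delta_\sigma F\delta_\sigma^{-1}$ and
$\sigma(\tilde g)=\delta_\sigma(\tilde g)$. Put
$$\alpha_\sigma=\sigma(J)\,\delta_\sigma\,J^{-1}.$$
From $J=J^{(1)}F$ we get $\alpha_\sigma^{(1)}=\alpha_\sigma$, so
$\alpha_\sigma$ is an automorphism of $\Pi$ over $A_v$. We have
$\sigma(\Lambda J^{-1})=\Lambda J^{-1}\alpha_\sigma^{-1}$. This says that
$\sigma\mapsto\alpha_\sigma^{-1}$ is the Galois action on the $v$-adic
realization of $\Pi_{oo}$.

We also have $\sigma(g)=\alpha_\sigma(g)$. Let $\tilde\sigma$ be a lift of
$\sigma$ to the algebraic closure of $K(z)$ that fixes $z$. Then
$\tilde\sigma Y$ and $\alpha_\sigma(Y)$ solve the same equation, so
$\tilde\sigma Y=\alpha_\sigma(Y)\,n$ for some $n\in\Pi(A_v)$. It follows that
\begin{equation}\label{eq:equiv}
\rho(\tilde\sigma^{-1}\tau\tilde\sigma)=n^{-1}\alpha_\sigma(\rho(\tau))\,n .
\end{equation}
So the geometric and the motivic Galois actions agree up to inner
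automorphisms of $\Pi(A_v)$.

\subsection{The kernel of the outer action}

\subsubsection{}
Suppose that $\sigma$ fixes $E_v$. By \ref{sss:E} it fixes $E$, so
$\alpha_\sigma=1$. Choose a lift $\tilde\sigma$ that acts coefficientwise on
$\Kb((\varpi_o))$. It fixes $G_o$ and $\Omega f_o$, so the element $n$ in
\eqref{eq:equiv} lies in $x_o(A_v)=\rho(I_o)$. Since $\rho$ is injective,
$\sigma$ acts on $\pi_v(X)$ by an inner automorphism.

\subsubsection{}
Conversely, suppose that $|B|\geq4$ and that $\sigma$ acts by an inner
automorphism. By \eqref{eq:equiv} and Zariski density, $\alpha_\sigma$ is
conjugation $w\mapsto\beta w\beta^{-1}$ by some $\beta\in\Pi(A_v)$. Looking at
weight one gives $\chi(\sigma)=1$. So $\sigma$ fixes $K(C[v^\infty])$, and
$\sigma(J)=\alpha_\sigma J$. Therefore
$$z_c:=h_c^{-1}\beta^{-1}\sigma(h_c)$$
commutes with every $e_c^{[n]}$.

This forces $z_c$ to be a series in the $e_c^{[n]}$ alone. Indeed, let $n$ be a
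power of $p$ greater than $m$. As $w$ runs over the words of weight $m$ that
involve another colour, the products $e_c^{[n]}w$ are distinct words. None of
them has the form $w'e_c^{[n]}$ with $w'$ of weight $m$.

Now $\sigma(Z_{ab})=z_a^{-1}Z_{ab}z_b$. So $\sigma$ fixes $Z_{ab}[w]$ whenever
$w$ neither begins with the colour $a$ nor ends with the colour $b$. By
\eqref{eq:formula} and \ref{sss:special}, it fixes the generators of $\cP$.

Let $\Xi$ be a sum \eqref{eq:nested} in which the $b_i$ have coefficients in
$\FF_q[T]$. Its coordinates are algebraic, since they satisfy Artin-Schreier
equations. The ring $\widehat{\Kb}$ has no $\FF_q[T]$-torsion, so by
\eqref{eq:key} the element $\varphi^N(\Xi)^{q^N}$ is fixed by $\sigma$. Put
$\FF_v=\FF_q[T]/v$. On $\Kb\otimes\FF_v$, both $\varphi$ and the $q$-th power
map are injective and commute with $\sigma$. Hence {\em $\sigma$ fixes $\Xi$
modulo $v$}. By multilinearity, the $b_i$ may here be any polynomials in the
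$u_k$ over $\FF_q[T]$ without constant term.

\subsubsection{}
Let $\OO\subset E_0$ be the ring of functions regular away from $v$. Let
$\mm\subset\OO$ be the ideal of those vanishing at all infinite places. Recall
that $E_0$ has constant field $\FF_q$ and that its infinite places have degree
one. We work in the field $E_0\otimes\FF_v$, and write $\xi$ and $\bar u_k$ for
the classes of $T$ and $u_k$.

The $\bar u_k$ are the conjugates of $\bar u_0$ over $E_0$. With $m=\deg v$ we
have $\bar u_m=\bar u_0$, so \eqref{eq:uk} gives
$$\bar u_0^{\,1-q^m}=\prod_{j=1}^m(\xi-t^{q^j}),\qquad
\bar u_1/\bar u_0^{\,q}=\xi^q-t^q .$$
Thus each $\bar u_k$ has its poles exactly at the places above $v$, and its
zeros exactly at the infinite places. At any other geometric point, the values
of the $\bar u_k$ determine the value of $t$. They also separate the points
with the same value of $t$, because the Galois group $\FF_v^\times$ of $E_0/K$
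multiplies $\bar u_0$ by a faithful character. Consequently
$$\Spec(\FF_v+\mm\otimes\FF_v)\to\Spec\FF_v[\bar u_0,\dots,\bar u_{m-1}]$$
is finite and bijective on geometric points. It is therefore a universal
homeomorphism, and every element of the first ring has a $p$-power in the
second.

In particular, each $b\in\mm$ has a $q$-power that is a polynomial in the
$\bar u_k$ without constant term. It follows that $\sigma$ fixes all the sums
\begin{equation}\label{eq:AS}
\sum_{d_1>\dots>d_r\geq0}b_1^{q^{d_1}}\cdots b_r^{q^{d_r}}\in\tilde K_\infty
\qquad(b_i\in\mm).
\end{equation}

\subsubsection{}\label{sss:tower}
It remains to see that the sums \eqref{eq:AS} generate $E_v$. Take a finite
Galois subextension of $E_v/E_0$. Its group is a $p$-group, so we can embed it
in a group of unipotent triangular matrices over $\FF_q$. The extension is
\'etale over the affine scheme $\Spec\OO$, over which every torsor under the
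unipotent triangular group scheme is trivial. By Lang's exact sequence, the
extension is generated by the entries of any unipotent triangular solution of
$Y=bY^{(1)}$, for a suitable unipotent triangular matrix $b$ over $\OO$.

Each infinite place splits completely, so the equation has a solution over its
residue field $\FF_q$. This forces $b\equiv1$ modulo $\mm$. The product
$Y=b\,b^{(1)}b^{(2)}\cdots$ therefore converges in $\tilde K_\infty$. It solves
the equation, and its off-diagonal entries are sums of series \eqref{eq:AS}.
So $\sigma$ fixes $E_v$, and we have proved our last result.

\begin{Theorem}
Let $v$ be any prime of $A$. The group $\pi_v(X)$ embeds as a Zariski dense
subgroup of the $v$-adic realization of $\Pi_{oo}$, compatibly with the outer
Galois actions. If $|B|\geq4$, the fixed field of the kernel of
$G_K\to\Out(\pi_v(X))$ in the separable closure of $K$ is the maximal pro-$p$
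extension of $K(C[v])$ that is unramified outside $v$ and completely split at
infinity.
\end{Theorem}

\subsubsection{Remarks}
(i) The hypothesis $|B|\geq4$ enters only through \eqref{eq:magic}. Theorem 1,
Theorem 2(a) and the first assertion of Theorem 3 hold for
$\PP^1-\{0,1,\infty\}$ and for every $q$. The other assertions remain open for
three punctures, and so for $q=2$.

(ii) We do not know whether $N=0$ is possible in Theorem 2(b). The proof uses
only words in the letters $e_c^{[q^k]}$, so there is room for improvement.

(iii) Classically the product of the local monodromies is trivial, and this
relation leads to the hexagon equation. Here the inertia groups generate a
free product. Any further functional equations for $\Phi_{ab}$ will need a
different geometric source. The endomorphisms of the Carlitz module, which
respect the local condition at $\infty$, are a natural place to look.

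\end{document}
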